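# Maximal intersecting families of linear size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m(r)$ be the least size of a maximal intersecting family of $r$-element sets. We prove that $m(r)=O(r)$, as conjectured by Kahn. With the known linear lower bounds, this determines the order of magnitude of $m(r)$. The previous upper bounds were $r^5$ for all $r$ and $r^2/2+O(r)$ for special values of $r$.

## 1. Introduction

A family $\mathcal F\subseteq\binom{\mathbb N}{r}$ is *maximal intersecting* if any two of its sets meet and no further $r$-set can be added without destroying this property. Determining the least size $m(r)$ of such a family is the basic saturation problem for uniform intersecting families. It goes back to Meyer [9] and to Erdős and Lovász [5]. Janzer [7], who found the order of magnitude in the non-uniform $k$-wise problem, records the order of magnitude of $m(r)$ as open.

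**Previous results.** A *cover* of a family is a set meeting all its sets. Let $g(r)$ be the least size of an intersecting family of $r$-sets with no cover of size less than $r$. Clearly $g(r)\le m(r)$.

* Erdős and Lovász [5] proved $g(r)\ge 8r/3-3$. Sivashankar [10] recently improved this linear bound. Dow, Drake, Füredi and Larson [4] proved $m(r)\ge3r$ for $r\ge4$.
* A projective plane of order $r-1$ gives $m(r)\le r^2-r+1$. Following work of Füredi [6], Boros, Füredi and Kahn [3] obtained $m(r)\le r^2/2+O(r)$ for infinitely many $r$. Blokhuis [2] proved $m(r)\le r^5$ for all $r$.
* Kahn [8] solved the Erdős–Lovász problem by proving $g(r)=O(r)$. He conjectured the stronger statement $m(r)=O(r)$; see also the introduction of [1].

To my knowledge, no bound $m(r)=o(r^2)$ was known, even along a subsequence. We prove Kahn's conjecture.

**Theorem 1.** *There is an absolute constant $A$ such that $m(r)\le Ar$ for all $r\ge1$. Hence $m(r)=\Theta(r)$.*

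We make no attempt to optimise the constant, which is very large. Theorem 1 follows from the next statement.

**Theorem 2.** *For every sufficiently large $r$ there is an intersecting family $\mathcal F\subseteq\binom{\mathbb N}{r}$ that has only $O(r)$ covers of size at most $r$.*

Indeed, an intersecting family of $r$-sets containing $\mathcal F$ consists of covers of $\mathcal F$. A largest such family is therefore maximal and has $O(r)$ sets. For the finitely many small $r$, use $\binom{[2r-1]}r$.

**Outline.** We take three copies of an explicit design with "rows" and "columns", arranged cyclically. A main set of $\mathcal F$ consists of a row of one copy, a column of the next, and boundedly many extra points. These ingredients are combined at random, so that a small cover cannot profit from mixing different ways of covering. This use of expansion together with transversal designs comes from Kahn [8].

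The new difficulty is that the main sets still have a huge number of small covers. To eliminate them we add $O(r)$ further sets, called *tests*. Some tests force a cover to contain the extra points of a main set. Others force it, through a rearrangement inequality, to contain an entire row and an entire column.

We must also control covers that resemble tests. To do this, we describe the tests by $O(r)$ clauses of bounded size and put these clauses among the extra points of the main sets. Thus the main sets and the tests determine each other.

**Conventions.** Put $\varepsilon=1/100$. Constants $\eta,n_0,p,c,K,d$ will be chosen in this order, and $r$ is sufficiently large in terms of all of them. Let $q$ be the largest integer with $q\equiv1\pmod{30}$ and $19q\le r-c$. Put
$$b=7q,\qquad a=r-c-b .$$
Then $r=a+b+c$ and $12q\le a<12q+570$.

## 2. The board

Split $[a]$ into ten intervals called *stages*. Stages 1–8 have length $q$, stage 9 has length $2q$, and stage 10 is the rest.

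Take 49 symbols called *bundles*. In each stage, partition them into seven *blocks* of size seven, and label the bundles in each block $0,\dots,6$. Stages 1–8 use the eight parallel classes of the affine plane of order 7, so any two bundles share a block in one of these stages. Stages 9 and 10 use a common partition, and a bundle labelled $\lambda$ in stage 9 is labelled $6-\lambda$ in stage 10.

The *board* $P$ is the set of triples $(x,\beta,h)$, where $x\in[a]$, $\beta$ is a block of the stage of $x$, and the *height* $h$ lies in $\{0,\dots,q-1\}$. A *column* consists of the points with a given $x$.

For each bundle $\kappa$ and each $v\in\{0,\dots,q-1\}$ there is a *row*. It has one point $(x,\beta,h)$ in each column, where $\beta$ is the block containing $\kappa$. If $\lambda$ is the label of $\kappa$ in that stage, then $h$ is given as follows.

* **Straight rule** (stages 1–8, and labels $0,1,2$ in stages 9–10): $h\equiv v+\lambda x\pmod q$.
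* **Folded rule** (labels $3,\dots,6$ in stages 9–10): put $y=v$ if $\lambda\in\{3,5\}$, and $y=q+v$ if $\lambda\in\{4,6\}$. If $y=2q-1$, then $h=0$. Otherwise $h$ is the distance from $y-x$ to the nearest multiple of $2q-1$.

The folded rule is the classical one-factorisation of $K_{2q}$. Rows and columns are together called *lines*.

**Lemma 3.** *There are $a$ columns, each of size $b$, and $7b$ rows, each of size $a$. Each point lies in exactly seven rows. Any two rows meet, and two distinct rows of the same bundle share at most four points.*

*Proof.* A bundle following the straight rule has exactly one row at each height in a given column. Each of the folded pairs $\{3,4\}$ and $\{5,6\}$ has exactly two. For $h>0$ these are given by $y\equiv x\pm h\pmod{2q-1}$ with $y\le 2q-2$. For $h=0$ they are the row with $y\equiv x$, $y\le2q-2$, and the row with $y=2q-1$. This proves the counts.

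Rows of different bundles meet in one of stages 1–8, since $1,\dots,6$ are invertible modulo $q$.

Two rows of the same bundle never meet under the straight rule. Under the folded rule they meet exactly once in any $2q-1$ consecutive columns. Every bundle is folded in stage 9 or stage 10, and each of these stages has length between $2q-1$ and $2(2q-1)$. ∎

Let $\ell=\lfloor\eta q\rfloor$, where $0<\eta\le1/100$. Split each of the following into intervals of length between $\ell$ and $2\ell$: the columns of each stage, the rows of each bundle (ordered by $v$), and the set of heights. The resulting sets of lines are *chunks*.

A *tile* consists of the points with a given column chunk, block and height interval. Define
$$u=7x+h,\qquad w=7x-h .$$
A *segment* is a non-empty level set of $u$ or of $w$ inside a tile. The segments of each of the two kinds partition $P$. A segment has at most one point in each column.

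**Lemma 4 (rigidity).** *Let $X\subseteq P$.*

1. *If $X$ has exactly one point in each column and meets every segment that meets a row $R$, then $X=R$.*
2. *If $|X|=b$, and $X$ meets every row and every segment that meets a column $C$, then $X=C$.*
3. *Let $Q$ be a segment. Suppose $X$ has at most one point in each column meeting $Q$, and no other points. If $X$ meets every row that meets $Q$, then $X=Q$.*

*Proof.* (1) Within a stage, the height of $R$ changes by at most 6 modulo $q$ between consecutive columns. Hence two points of $R$ in one tile satisfy $|h-h'|\le6|x-x'|$. So, within a tile, both $u$ and $w$ strictly increase along $R$.

Thus $R$ meets $a$ segments of each kind. As $|X|=a$, the set $X$ has exactly one point in each of them. In every tile, therefore, $X$ and $R$ have the same $u$-values and the same $w$-values, without repetitions.

The row $R$ pairs these values in increasing order. By the rearrangement inequality, the sum of $(u+w)^2$ over $X$ in the tile is at most the sum over $R$, with equality only if $X$ and $R$ agree there. Over the whole board, both sums equal $196\sum_{x=1}^a x^2$. So $X=R$.

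(2) Within a tile, $u$ and $-w$ strictly increase along $C$. As before, $X$ and $C$ have the same $u$-values and $w$-values in each tile. The sum of $(u-w)^2=4h^2$ over $X$ in the tile is at most the sum over $C$, with equality only if they agree there.

In particular, $X$ lies in the stage of $C$. By Lemma 3, $X$ meets each row exactly once. The rows with label 0 then show that each pair $(\beta,h)$ occurs exactly once in $X$, as it does in $C$. So the two total sums are equal, and $X=C$.

(3) Within the tile of $Q$, the rows with labels 0 and 1 are the level sets of $h$ and $h-x$ respectively. Here we use that $h-x$ varies by less than $q$ on a tile. Both functions are injective on $Q$.

Since $|X|\le|Q|$, it follows that $|X|=|Q|$, that $X$ lies in this tile, and that each of $x$, $h$, $h-x$ takes the same values on $X$ as on $Q$. Hence every polynomial of degree at most two in $x,h$ has the same sum over $X$ as over $Q$. If $Q$ has equation $7x\pm h=k$, apply this to $(7x\pm h-k)^2$ to get $X=Q$. ∎

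**Lemma 5.** *There is an absolute constant $K_0$, independent of $\eta$, with the following properties. The lines meeting a tile belong to at most $K_0$ chunks. A tile has at most $K_0\ell$ segments. These segments can be ordered so that those meeting any given line form at most $K_0$ intervals.*

*Proof.* A straight row meeting the tile has $v\equiv h-\lambda x\pmod q$ for some point of the tile. A folded row meeting it has $y\equiv x\pm h\pmod{2q-1}$ or $y=2q-1$. These values lie in boundedly many intervals of length at most $14\ell$. Each of $u,w$ takes at most $16\ell$ values on the tile. This gives the first two assertions.

Inside a tile, a row consists of at most two straight pieces, each over consecutive columns and with slope in $\{-1,0,\dots,6\}$. So on any line, the values of $u$ in the tile form at most two arithmetic progressions with differences in $[13]$. The same holds for $w$. Order the segments first by kind, then by the residue of their value modulo $13!$, and then by their value. ∎

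**Marks.** Take three disjoint boards $P_i$, $i\in\mathbb Z_3$. Their points are called *board points*. Order each chunk cyclically, and write $L'$ for the successor of a line $L$.

Give every line $L$ seven *marks*. A mark $\mu$ of $L$ consists of three new points:

* an *anchor* $o_\mu$;
* a point $t_\mu$, called a *tag of $L$*;
* a point $t'_\mu$, called a *tag of $L'$*.

The set $L_\mu=L\cup\{o_\mu,t_\mu\}$ is a *marked line*. Let $P_i^+$ be $P_i$ together with the points of all its marks.

## 3. Programs

A program is a device for describing a list of large sets by small clauses.

### 3.1 The general construction

A *program* $\pi$ has the following data.

* A set of *states* $[n_1]\times\dots\times[n_k]$, with $k\le4$ and $n_1=6$. The *colour* of a state $s$ is $s_1$. A *box* is a product of intervals in the state set.
* A set of points called *outputs*, each either *on* or *off* in each state. For each output, the states where it is on form a union of at most $K_1$ boxes, as do the states where it is off. Here $K_1$ is an absolute constant.
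* Possibly some *slots*. These are pairwise disjoint marked columns, each containing exactly one output.
* A *length*, equal to $r$ or $r-1$.

We construct pairwise disjoint sets called *variables*, and a set $V(s)$ for each state $s$. The set $V(s)$ contains all outputs that are on, and the further points specified below. Every point newly introduced here has a *colour* in $[6]$.

1. Each slot is a variable.
2. Each output $z$ outside the slots has a *switch* $\{z,z_1,\dots,z_6\}$, where $z_\sigma$ has colour $\sigma$. If $z$ is off, $V(s)$ contains $z_{s_1}$.
3. There are two disjoint *banks* of *counters*. For each $j\le k$ and $1\le\theta<n_j$, each bank has a counter $Y^0_{j,\theta}\cup Y^1_{j,\theta}$. Its two parts each have one point of each colour. The set $V(s)$ contains the point of colour $s_1$ in $Y^1_{j,\theta}$ if $s_j>\theta$, and in $Y^0_{j,\theta}$ otherwise.
4. *Fillers* are added until the number of variables equals the length. A filler has one point of each colour, and $V(s)$ contains its point of colour $s_1$.

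Thus $V(s)$ has exactly one point in each variable, except that it misses the slots whose output is off. Write $\Omega_\pi$ for the union of the variables.

For a bank and a box $I=\prod_j[l_j,l'_j]$, put
$$N(I)=\bigcup_{j:\,l_j>1}Y^0_{j,l_j-1}\ \cup\bigcup_{j:\,l'_j<n_j}Y^1_{j,l'_j}.$$
Then $V(s)$ misses $N(I)$ if and only if $s\in I$.

For each point $z\in\bigcup_sV(s)$, express $\{s:z\in V(s)\}$ as a union of at most $K_1$ boxes. The *clauses* of $\pi$ are:

* all variables other than slots;
* the sets $Y^1_{j,\theta}\cup Y^0_{j,\theta+1}$, in each bank;
* the sets $N(I)\cup\{z\}$, for each bank, each $z$, and each box $I$ chosen for $z$.

There are $O(r)$ clauses, with an absolute implied constant. Each has at most 49 points, and at most one of these is an output. Every $V(s)$ meets every clause.

**Lemma 6.** *Suppose $T$ meets every clause of $\pi$, and at most one variable contains more than one point of $T$. Then $T\supseteq V(s)$ for some state $s$.*

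*Proof.* In one of the two banks, $T$ has exactly one point in every counter. By the clauses of the second kind, there is a state $s$ such that this point lies in $Y^1_{j,\theta}$ exactly when $s_j>\theta$. In this bank, $T$ misses $N(I)$ for every box $I$ containing $s$. The clauses of the third kind now give $V(s)\subseteq T$. ∎

**Links.** We shall use boundedly many programs. For each pair $\pi,\pi'$, reserve six fillers $X_1,\dots,X_6$ of $\pi$ and six fillers $X'_1,\dots,X'_6$ of $\pi'$, using different fillers for different pairs. Identify the point of colour $\sigma$ in $X_\tau$ with the point of colour $\tau$ in $X'_\sigma$. This point has colour $\sigma$ in $\pi$ and colour $\tau$ in $\pi'$.

As a result, any two sets $V(s)$ from different programs meet. Unreserved fillers are called *free*.

A coloured point belongs to at most two programs. The identified points in any one clause all lie in one filler. So they are all shared with the same other program, and they all have the same colour in that program.

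### 3.2 Three kinds of programs

**Tile programs.** There is one for each tile of each board. It *watches* every chunk containing a line that meets the tile. It also watches one row chunk of the same board whose rows all miss the tile. Lines in watched chunks, and their marked versions, are also called watched.

Its states are pairs $s=(\sigma,Q)$. Here $Q$ is either empty or a segment of the tile, with the segments ordered as in Lemma 5. Its outputs are all tags of watched lines, and a tag of $L$ is on exactly when $L\cap Q=\emptyset$. Lemma 5 gives the condition on boxes.

For each watched column $C$, one marked column $C_\mu$ is made a slot, with output $t_\mu$. The length is $r$. The *tests* of the program are the $r$-sets $V(s)\cup Q$.

**Chunk programs.** There is one for each chunk of each board, and it watches just that chunk. Its outputs are all points of the marks of the lines in the chunk. Its states are pairs $(\sigma,\mu)$, where $\mu$ runs through these marks in any order.

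In state $(\sigma,\mu)$, the outputs that are on are $t_\mu$, $t'_\mu$, and all anchors $o_\nu$ with $\nu\ne\mu$. There are no slots, the length is $r$, and the tests are the sets $V(s)$.

Tile and chunk programs are together called *board programs*. By Lemma 5, each has $O(\ell)$ variables other than fillers, with an absolute implied constant. Fix $\eta$ so small that this number is at most $\varepsilon q$. Then each board program has at least $(1-\varepsilon)r$ free fillers.

The number of board programs is bounded by a constant $n_0$ depending only on $\eta$. Put
$$p=6n_0+61,\qquad c=3p-1 .$$

**Pin programs.** There are $p$ of these. They watch nothing, have no slots, and have length $r-1$.

Let $d\ge4/\varepsilon$ be a constant to be fixed later, and let $M=\lfloor(1-\varepsilon)r/d\rfloor$. The outputs of each pin program are new points, called *vertices*, indexed by $[M]\times[d]$. There are at least $(1-2\varepsilon)r$ of them. An *edge* is a pair of vertices with the same first coordinate. There are at least $rd/4$ edges.

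The states are $(\sigma,i,j,j')\in[6]\times[M]\times[d]\times[d-1]$. Let $j^*$ be the $j'$-th element of $[d]\setminus\{j\}$. The vertices that are off are those of $[M]\times\{j\}$, together with $(i,j^*)$.

Whether $(i_0,j_0)$ is on depends only on how $i$ compares with $i_0$, and how $j,j'$ compare with $j_0-1$ and $j_0$. So the condition on boxes holds. There are $2M+O(d)$ counters, which leaves room for the fillers needed for links.

Two properties are immediate.

* **(P1)** Each $V(s)$ misses exactly one edge, denoted $e(s)$.
* **(P2)** Given at most two vertices and at most five coloured points, some $V(s)$ misses all of them.

The tests of the pin programs are defined in the next section.

## 4. The family

### 4.1 Records

Take $c$ disjoint *pools*, each of $2r$ new points. A *record* consists of:

* a *type* $g\in\mathbb Z_3$;
* a mark $\rho$ of a row $R$ of $P_g$;
* a mark $\gamma$ of a column $C$ of $P_{g+1}$;
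* a set $E$ of size $c-2$.

The set $E$ is the union of $\{o_\rho,o_\gamma\}$, a *contribution* from each program, and padding.

A program that watches $R$ or $C$ contributes nothing. The *standard* contribution of any other board program is a free filler. The standard contribution of a pin program is an edge. We allow only the following departures from the standard.

* At most one program may contribute an arbitrary clause of its own. It must be a pin program or a board program on $P_{g+2}$.
* If this clause contains points identified with points of a second program, and the second program is a pin program, then the second program must contribute a switch.

So far there are at most $2+6n_0+2p+49+7=c-2$ points. Pad to size $c-2$ with one point from each of the first few pools.

The record gives two $r$-sets, its *first* and *second members*:
$$R\cup C\cup\{t_\rho,t_\gamma\}\cup E,\qquad R'\cup C'\cup\{t'_\rho,t'_\gamma\}\cup E .$$

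The definitions and Lemma 3 give the following facts.

* **(R1)** $E$ contains no board point. It meets $P_g^+\cup P_{g+1}^+$ in exactly $\{o_\rho,o_\gamma\}$, and it has at most one point in $P_{g+2}^+$.
* **(R2)** If a pin program $\pi$ contributes an edge, then both members meet $\Omega_\pi$ in exactly that edge.
* **(R3)** If $\pi$ watches $R$ or $C$, then all coloured points of $\pi$ in $E$ have the same colour in $\pi$.
* **(R4)** The two members share at most $c+2$ points.

### 4.2 Choosing the records

A *demand* is a marked line or a clause of a specified program. A *random record for a demand $D$* is generated as follows.

If $D$ is a marked line, it determines the type and one of the two marks. If $D$ is a clause of $\pi$, then $\pi$ contributes $D$. In that case the type is $i+1$ if $\pi$ is a board program on $P_i$, and $0$ if $\pi$ is a pin program.

Choose the unspecified marks uniformly and independently. Then choose all remaining contributions and all padding points uniformly and independently. These contributions are standard, except for a switch when the rule above requires one.

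The first member $F$ of this record has the following properties.

* **(D1)** $F\supseteq D$, and each point outside $D$ lies in $F$ with probability at most $3/r$.
* **(D2)** If $D$ is a clause of $\pi$ or a marked line watched by $\pi$, then $F\cap\Omega_\pi\subseteq D$.
* **(D3)** If $D$ is a marked column of $P_i$ or a marked row of $P_{i+1}$, then $F\cap(P_i^+\cup P_{i+1}^+)=D$.

For (D1), the probability is at most $1/b$ for a point of some $P_i^+$, and at most $2/((1-2\varepsilon)r)$ for any other point. For (D2), note that the randomly chosen lines lie outside the board of $\pi$, if it has one. Also, free fillers, edges and switches contributed by other programs miss $\Omega_\pi$. For (D3), the randomly chosen line lies in $P_{i+2}$ and all contributions are standard.

Put
$$\Lambda=2c+1,\qquad \delta=(\varepsilon^2/2)^{\,n_0+p+1}\,2^{-c}.$$
Call $D$ *open* for a set $Z$ if $\Pr(F\cap Z=\emptyset)\ge\delta$. By (D1):

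* **(D4)** If $|Z|\le3\varepsilon r$, then every demand disjoint from $Z$ is open for $Z$.

**Lemma 7 (expansion).** *For suitable constants $K$ and $d$, one can choose $K$ records for each demand, each a possible outcome of the experiment above, so that no edge is contributed twice and the following holds. For every set $Z$ with $|Z|\le r$, at most $|Z|/\Lambda$ demands are open for $Z$ and have all their $K$ first members met by $Z$.*

*Proof.* Call the lines and the non-board points of the construction *atoms*. The numbers of atoms and of demands are at most $K_2r$, for a constant $K_2\ge8$ independent of $K$ and $d$.

Choose $\alpha>0$ so small that
$$\min\{1-\delta/2,\ 6x\}\le\Big(\frac{x}{\mathrm eK_2}\Big)^{\alpha}\qquad(0<x\le1).$$
Take integers $K\ge10\Lambda/\alpha$ and $d\ge8pKK_2/\delta$.

Sample the records one at a time, conditioning each on not reusing an edge. At every step, the excluded event has probability at most $pKK_2r/(rd/4)\le\delta/2$.

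Let $|Z|=z\ge1$ and put $\xi=z/(\mathrm eK_2r)$. An open demand is disjoint from $Z$. So, whatever the earlier choices, a first member chosen for an open demand meets $Z$ with probability at most
$$\frac{\min\{1-\delta,\ 3z/r\}}{1-\delta/2}\le\min\{1-\delta/2,\ 6z/r\}\le\xi^\alpha .$$

Which demands are open, and which members meet $Z$, depend only on the set of atoms met by $Z$. This set has size at most $8z$, so there are at most $\xi^{-8z}$ possibilities for it.

Put $k=\lfloor z/\Lambda\rfloor+1\le z$. There are at most $\xi^{-z}$ sets of $k$ demands. For $k$ given open demands, all their first members meet $Z$ with probability at most $\xi^{\alpha Kk}\le\xi^{10z}$. The total failure probability is therefore at most
$$\sum_{z=1}^r\Big(\frac{z}{\mathrm eK_2r}\Big)^{z}\le\sum_{z\ge1}(8\mathrm e)^{-z}<1. \qquad ∎$$

Fix these records. We now add more, so that **every edge of every pin program is contributed to exactly one record**.

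First, equalise the numbers of used edges in the pin programs. To do so, add records in which one pin program contributes a switch and all other contributions are standard, always using fresh edges. At most $pKK_2r$ additions are needed, and there are enough edges because $d\ge4(p+1)KK_2$. Then add records with only standard contributions and fresh edges, until the edges run out. The total number of records is $O(r)$.

For a state $s$ of a pin program, let $E(s)$ be the set $E$ of the record using the edge $e(s)$. The *tests* of the pin program are
$$V(s)\cup\{z\},\qquad z\in E(s).$$
By (R2), $V(s)$ misses both members of this record. In particular, these tests have size $r$.

Let $\mathcal F$ consist of both members of every record and all tests of all programs.

**Lemma 8.** *The family $\mathcal F$ is intersecting.*

*Proof.* Members of the same type contain rows of the same board, so they meet. For members of different types, one contains a row and the other a column of a common board.

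Tests of different programs meet through the links. Two tests of the same program share an output. For a tile program this is a tag of the extra watched chunk, for a chunk program an anchor, and for a pin program a vertex.

It remains to compare a test of $\pi$, in state $s$, with a member of a record.

* If $\pi$ contributes a clause to the record, then $V(s)$ meets that clause. This includes fillers and switches.
* If $\pi$ contributes an edge other than $e(s)$, then $V(s)$ meets it. If it contributes $e(s)$, then the test contains a point of $E(s)$.
* Otherwise $\pi$ watches a line $L$ of the member. If $\pi$ is a tile program, either $Q$ meets $L$ or all tags of $L$ are on. If $\pi$ is a chunk program, either the anchor of the relevant mark is on or both its tags are on.

In every case the two sets meet. ∎

## 5. Counting the covers

Let $T$ be a cover of $\mathcal F$ with $|T|\le r$. We show that there are only $O(r)$ possibilities for $T$.

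### Case 1: $|T\cap\Omega_\pi|\ge(1-3\varepsilon)r$ for some program $\pi$

Put $Z=T\setminus\Omega_\pi$. Let $k$ be the number of clauses and slots of $\pi$ that $T$ misses. Each of these is a demand that is open for $Z$, by (D4). Its first members meet $T$, so they meet $Z$, by (D2). Lemma 7 gives $k\le|Z|/\Lambda$.

There are at least $r-1$ pairwise disjoint variables, so
$$r\ge|T|\ge r-1-k+|Z|.$$
Thus $|Z|\le1+|Z|/\Lambda$. This gives $|Z|\le2<\Lambda$, and hence $k=0$.

So $T$ meets every clause and every variable, and at most one variable contains more than one point of $T$. By Lemma 6, $T\supseteq V(s)$ for some state $s$.

If $\pi$ is a chunk program, then $T=V(s)$.

If $\pi$ is a pin program, then $T$ has at most one further point. It must lie in both members of the record using $e(s)$. By (R4), there are at most $c+2$ choices.

Suppose $\pi$ is a tile program on $P_i$, and $s=(\sigma,Q)$. Then $T$ consists of exactly one point from each variable. So $T\setminus V(s)$ consists of one point from the slot of each column meeting $Q$.

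Let $R$ be a row meeting $Q$, and let $\rho$ be a mark of $R$. By (D2), applied to a record for the demand $R_\rho$, the set $T$ meets $R_\rho$. Now $o_\rho\notin\Omega_\pi$. Also $t_\rho\notin T$, since this tag is off and $V(s)$ already has a point in its switch. Hence $T$ meets $R$. By Lemma 4(3), or trivially if $Q$ is empty, $T\cap P_i=Q$. Therefore $T=V(s)\cup Q$.

The programs have $O(r)$ states in total, so Case 1 gives $O(r)$ covers.

### Case 2: $|T\cap\Omega_\pi|<(1-3\varepsilon)r$ for every program $\pi$

Write $\tau_i=|T\cap P_i^+|$. Each board has $7a$ marked columns, and a point lies in at most 7 of them. It has $49b$ marked rows, and a point lies in at most 49 of them.

**Step 1: almost all of $T$ lies on two boards.**

A random standard contribution of any program misses $T$ with probability at least $\varepsilon^2/2$. For a board program, this holds because $T$ misses at least $2\varepsilon r$ free fillers. For a pin program, $T$ misses at least an $\varepsilon$-fraction of the vertices. By convexity, the fraction of edges it misses is at least $\varepsilon(\varepsilon d-1)/(d-1)\ge\varepsilon^2/2$. Also, $T$ misses at least half of each pool.

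Suppose $\tau_{i+1}<(1-\varepsilon)a$. Then $T$ misses at least an $\varepsilon$-fraction of the marked columns of $P_{i+1}$. By the choice of $\delta$, every marked row of $P_i$ missed by $T$ is open for $T$. Lemma 7, with $Z=T$, shows that there are at most $r/\Lambda\le49\varepsilon b$ such marked rows. Hence, for every $i$,
$$\tau_i\ge(1-\varepsilon)b\qquad\text{or}\qquad\tau_{i+1}\ge(1-\varepsilon)a. \tag{1}$$

Since $r=19q+O(1)$, we have $3(1-\varepsilon)b>r$ and $2(1-\varepsilon)a>r$. So exactly one index $i$ has $\tau_i\ge(1-\varepsilon)a$. The argument is the same for each index, so suppose $\tau_1\ge(1-\varepsilon)a$. Then (1), with $i=2$, gives $\tau_2\ge(1-\varepsilon)b$. Consequently
$$Z=T\setminus(P_1^+\cup P_2^+)$$
has size at most $\varepsilon r+c\le3\varepsilon r$.

**Step 2: $|Z|\le c$.**

Let $k$ be the total number of marked columns of $P_1$ and marked rows of $P_2$ missed by $T$. By (D3), (D4) and Lemma 7, $k\le|Z|/\Lambda$.

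Since $\tau_1+\tau_2\ge a+b-k$, we have $|Z|\le c+k$. Thus $|Z|\le2c<\Lambda$, and so $k=0$. It follows that
$$\tau_1\ge a,\qquad\tau_2\ge b,\qquad|Z|\le c .$$

**Step 3: $T$ contains the set $E$ of a record.**

All points of $T$ that belong to pin programs lie in $Z$. Give each pin program weight 1 for each of its vertices in $Z$, and weight $1/2$ for each of its coloured points in $Z$. The total weight is at most $c<3p$, so some pin program has weight less than 3.

By (P2), this program has a state $s$ with $V(s)\cap T=\emptyset$. Since $T$ meets $V(s)\cup\{z\}$ for every $z\in E(s)$, we get $T\supseteq E(s)$. Write $g,R,\rho,C,\gamma,E$ for the data of this record.

**Step 4: at most two points of $T$ remain unaccounted for.**

By (R1), $|Z|\ge|E|-3=c-5$. Hence $\tau_1\le a+5$ and $\tau_2\le b+5$.

Suppose $T$ misses $j\ge1$ columns of $P_1$. It meets all seven marked versions of each of them, so
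$$\tau_1\ge(a-j)+7j\ge a+6,$$
a contradiction. Similarly, if $T$ misses $j\ge1$ rows of $P_2$, then
$$\tau_2\ge(7b-j)/7+7j\ge b+6,$$
again a contradiction.

So $T$ meets every column of $P_1$ and every row of $P_2$. It therefore contains at least $a$ points of $P_1$, at least $b$ points of $P_2$, and the $c-2$ non-board points of $E$. This accounts for $r-2$ points.

**Step 5: identifying $T$.**

Let $\pi$ be a board program watching $R$ or $C$. By (R3) and Step 4, the coloured points of $\pi$ in $T$ use at most three colours. Choosing a state of another colour gives the following.

> $(*)$ For every state of $\pi$, the set $T$ contains an output that is on or, if $\pi$ is a tile program, meets the set $Q$ of that state.

Here we use that neither the outputs that are on nor the set $Q$ depend on the colour of the state.

Apply $(*)$ with $Q=\emptyset$ to a tile program watching $R$, and to one watching $C$. This shows that $T$ contains a tag in $P_g^+$ and a tag in $P_{g+1}^+$. Neither lies in $E$, by (R1). So $T$ consists of exactly these two tags, the set $E$, $a$ points of $P_1$, and $b$ points of $P_2$.

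Next apply $(*)$ to the chunk program watching $R$, with the mark $\rho$. The only anchor of $T$ in $P_g^+$ is $o_\rho$, which is off. So the tag of $T$ in $P_g^+$ is $t_\rho$ or $t'_\rho$. It is a tag of a row $R^*\in\{R,R'\}$. In the same way, the other tag is $t_\gamma$ or $t'_\gamma$, and it is a tag of a column $C^*\in\{C,C'\}$.

Let $Q$ be any segment meeting $R^*$. Its tile program watches the chunk of $R^*$, which is also the chunk of $R$. In the states with segment $Q$, the only tag of $T$ in $P_g^+$ is off. By $(*)$, $T$ meets $Q$. Likewise, $T$ meets every segment that meets $C^*$.

In particular, $T$ meets both $P_g$ and $P_{g+1}$. Since $T\cap P_0=\emptyset$, we have $g=1$. Parts (1) and (2) of Lemma 4 now give
$$T\cap P_1=R^*,\qquad T\cap P_2=C^* .$$

Thus $T$ is determined by a record and one of four choices of tags. Case 2 also gives $O(r)$ covers. Together with Lemma 8, this proves Theorem 2, and hence Theorem 1. ∎
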